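# Rigidity of second quantization for q-Gaussian and q-Araki–Woods factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $0<|q|<1$. We show that every isomorphism between $q$-Araki–Woods factors of *large* orthogonal representations of $\mathbb R$ is a second quantization, up to an inner automorphism. Every representation with a weakly mixing part is large, and so is the trivial representation on $\ell^2$. This classifies these factors completely and computes their outer automorphism groups. The $q$-Gaussian factor on infinitely many generators has trivial fundamental group, and we determine all its embeddings into its amplifications.

## 1. Introduction

Let $-1<q<1$, and let $U$ be a continuous orthogonal representation of $\mathbb R$ on a separable real Hilbert space $H_{\mathbb R}$ of dimension at least 2. Hiai [H] associated with these data a von Neumann algebra $\Gamma_q(H_{\mathbb R},U)$. For trivial $U$ it is the $q$-Gaussian II$_1$ factor $\Gamma_q(H_{\mathbb R})$ of [BS, BKS]. Otherwise it is a type III factor [KSW]. An isometric intertwiner $O$ of representations induces a homomorphism $\Gamma_q(O)$, its second quantization. The classification problem asks how much of $(q,U)$ the factor remembers.

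**Previous results.**

- In finite dimension and for small $|q|$, the factor does not depend on $q$ (Guionnet–Shlyakhtenko [GS], Nelson [N]).
- Caspers [C], building on [BCKW], proved that $\Gamma_q(\ell^2_{\mathbb R})\not\cong\Gamma_0(\ell^2_{\mathbb R})$ for $q\ne0$. Ding and Tan [DT] proved type III analogues.
- Ding and Yang [DY] proved that $\Gamma_q(\ell^2_{\mathbb R})$ remembers $q$.
- Isono [I] computed Connes' $\tau$-invariant and constructed a continuum of non-isomorphic $q$-Araki–Woods factors with the same $\tau$-invariant. He also proved that $\Gamma_q(O)$ is outer for $O\neq1$.

To my knowledge, the classification in terms of $U$ and the computation of the automorphism groups were open, as was the fundamental group of $\Gamma_q(\ell^2_{\mathbb R})$ for $q\ne0$.

**New results.** Write the complexification of $U_s$ as $\Delta^{-is}$. Call $U$ **large** if
$$\operatorname{Tr}\,(\Delta+\Delta^{-1})^{-1}=\infty .$$
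This fails only if $U$ is almost periodic and the eigenvalues of $\Delta$, counted with multiplicity, satisfy $\sum\min(\lambda,\lambda^{-1})<\infty$.

**Theorem A.** *Let $0<|q|,|t|<1$, let $(H_{\mathbb R},U)$ and $(K_{\mathbb R},V)$ be large, and put $M=\Gamma_q(H_{\mathbb R},U)$. Let $p\in M_n(M)$ be a projection and let $\theta:\Gamma_t(K_{\mathbb R},V)\to pM_n(M)p$ be a $*$-isomorphism. Then $t=q$ and*
$$\theta(a)=v\,\Gamma_q(O)(a)\,v^* .$$
*Here $O:K_{\mathbb R}\to H_{\mathbb R}$ is a surjective isometry with $OV_s=U_sO$, and $v\in M_{n,1}(M)$ satisfies $v^*v=1$ and $vv^*=p$. The map $O$ is unique, and $v$ is unique up to a phase.*

**Corollary B.** *Let $0<|q|,|t|<1$ and let $U,V$ be large.*

1. *$\Gamma_q(H_{\mathbb R},U)\cong\Gamma_t(K_{\mathbb R},V)$ if and only if $q=t$ and $U\cong V$.*
2. *$\operatorname{Out}\Gamma_q(H_{\mathbb R},U)$ is isomorphic to the group of orthogonal operators commuting with $U$.*
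3. *$\Gamma_q(\ell^2_{\mathbb R})$ has trivial fundamental group and outer automorphism group $\mathcal O(\ell^2_{\mathbb R})$.*

**Theorem C.** *Let $0<|q|\le|t|<1$ and $M=\Gamma_q(\ell^2_{\mathbb R})$. Let $\theta:\Gamma_t(\ell^2_{\mathbb R})\to pM_n(M)p$ be a unital normal $*$-homomorphism, with $p\ne0$. Then $t=q$, the number $m=(\operatorname{Tr}\otimes\tau)(p)$ is an integer, and*
$$\theta(a)=\sum_{j=1}^m v_j\,\Gamma_q(O_j)(a)\,v_j^*$$
*for isometries $O_j$ of $\ell^2_{\mathbb R}$ and $v_j\in M_{n,1}(M)$ with $v_i^*v_j=\delta_{ij}$. In particular, every finite index subfactor of $M$ has integer index.*

These statements fail at $q=0$, where $\Gamma_0(\ell^2_{\mathbb R})=L(\mathbb F_\infty)$ has fundamental group $\mathbb R_{>0}$. By [GS, N], some size condition is also necessary. We do not classify the factors of non-large representations, nor embeddings with $|t|<|q|$.

**Method.** The guiding idea is Georgescu's [G]. Modulo compact operators, an operator built from fields sees an escaped particle together with a fresh copy of the whole Fock space. This extraction can be iterated, and a gap in the resulting essential spectrum produces a ground state.

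We push escaping particles of the source through $\theta$ and extract them in the Fock space of the target. Exchanging two of them costs a factor $t$. This forces $|t|\le|q|$, and in the case of equality the two extracted letters must be *adjacent*. Iterating gives long unbroken blocks, which decouple the two sides of a word. An essential norm estimate then shows that the state to the left of the block is normal. Its support yields $v$.

## 2. Fock space

### Standard facts

Inner products are linear in the second variable, and we write elementary tensors as words. The space $F(H)=F_q(H)$ is the Hilbert direct sum of the spaces $H_q^{\otimes d}$, $d\ge0$, with inner product
$$\langle h_1\cdots h_d,\,g_1\cdots g_d\rangle=\sum_{\pi\in S_d}q^{\operatorname{inv}\pi}\prod_i\langle h_i,g_{\pi(i)}\rangle .$$
In each degree this norm is equivalent to the undeformed one. Let $\Omega$ be the vacuum and $N$ the degree operator. The creation operators $\ell(h)w=hw$ and $r(h)w=wh$ are bounded, $\ell(h)$ commutes with $r(g)$, and
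$$\ell(h)^*\ell(g)=\langle h,g\rangle+q\,\ell(g)\ell(h)^*,\qquad \ell(h)^*r(g)=\langle h,g\rangle q^N+r(g)\ell(h)^*. \tag{1}$$
Every statement about left operators has a mirror image for right operators. We use the following facts from [BS, BKS, B, S1, H].

**(F1)** Concatenation $H_q^{\otimes a}\otimes H_q^{\otimes b}\to H_q^{\otimes(a+b)}$ has norm at most $C^{1/2}$, where $C=\prod_{j\ge1}(1-|q|^j)^{-1}$. Its adjoint is $w\mapsto\sum_{|I|=a}q^{\iota(I)}w_I\otimes w_{I^c}$, where $\iota(I)=\#\{(i,j)\in I\times I^c:j<i\}$.

**(F2)** As a module over $C^*(\ell(h):h\in H)$, the space $F(H\oplus G)$ is a multiple of $F(H)$. Indeed, by induction on the degree it is generated by the common kernel of the $\ell(h)^*$, and (1) determines all inner products.

**(F3)** The pair $(H_{\mathbb R},U)$ is encoded by a standard real subspace $H_{\mathbb R}$ of a complex Hilbert space $H$. The operator $S(h+ih')=h-ih'$ has polar decomposition $J\Delta^{1/2}$, and $U_s=\Delta^{-is}|_{H_{\mathbb R}}$. Equivalences of representations correspond to unitaries carrying one real subspace onto the other.

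Put $H_{\mathbb R}'=\{g:\operatorname{Im}\langle g,H_{\mathbb R}\rangle=0\}$, so that $H_{\mathbb R}''=H_{\mathbb R}$. Let $\mathcal A_\ell$ be the unital algebra generated by the operators $s(h)=\ell(h)+\ell(h)^*$, $h\in H_{\mathbb R}$. Let $\mathcal A_r$ be the one generated by $r(g)+r(g)^*$, $g\in H_{\mathbb R}'$. Then $M=\Gamma_q(H_{\mathbb R},U)=\mathcal A_\ell''$, its commutant is $\mathcal A_r''$, and $\Omega$ is cyclic and separating. For $k$ in the relevant domain,
$$\ell(k)+\ell(Sk)^*\in\mathcal A_\ell,\qquad r(k)+r(S^*k)^*\in\mathcal A_r.$$
By (F2) and (1), $M$ and $M'$ act normally on every $F(H\oplus G)$ and commute there. Second quantization is given by $\Gamma_q(O)(s(h))=s(Oh)$.

**(F4)** The formula $T_q(a)\Omega=q^Na\Omega$ defines a normal unital completely positive map on $M$, and likewise on $M'$. Its fixed points are the scalars. The algebra $\mathcal A_\ell$ is spanned by Wick words. A Wick word of degree $d$ is a linear combination of products of $d$ creation and annihilation operators, with the creation operators on the left. Hence (1) gives, for $e,f\perp H\oplus G$ and $a\in\mathcal A_\ell$,
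$$\ell(e)^*a\,\ell(f)=\langle e,f\rangle\,T_q(a)\quad\text{on }F(H\oplus G). \tag{2}$$

### Two lemmas

Both lemmas hold, with the same proofs, after tensoring with a fixed Hilbert space. We assume $q\ne0$.

In $F(E\oplus G_1\oplus G_2)$, consider words in which each letter lies in one of the three summands. We call that summand the *colour* of the letter. Let $\mathcal S_{12}$ be the closed span of the words that contain letters from both $G_1$ and $G_2$, with all $G_1$-letters before all $G_2$-letters. Define $\mathcal S_{21}$ symmetrically.

**Lemma 1.** *Unit vectors $\zeta\in\mathcal S_{12}$ and $\zeta'\in\mathcal S_{21}$ satisfy $|\langle\zeta,\zeta'\rangle|\le|q|$.*

*If $\langle\zeta,\zeta'\rangle=\varepsilon q$ with $\varepsilon=\pm1$, then $\zeta$ lies in the closed span of the words $wg_1g_2w'$, where $g_i\in G_i$ and $w,w'$ are words in $E$. Moreover $\zeta'=\varepsilon\sigma\zeta$, where $\sigma$ is the isometry $wg_1g_2w'\mapsto wg_2g_1w'$.*

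The inequality is akin to the swap estimate in [DY]. The proof uses the classical description of the inversion number by walls [BJS].

*Proof.* Decompose orthogonally according to the numbers $a,b,c$ of letters from $G_1,G_2,E$. Define $\langle\cdot,\cdot\rangle_*$ like the $q$-inner product, but without counting inversions between a $G_1$-letter and a $G_2$-letter.

This form is positive. To see this, fix $a,b,c$ and put $d=a+b+c$. Colour the labels $1,\dots,d$ by giving the first $a$ the colour $G_1$, the next $b$ the colour $G_2$, and the rest the colour $E$. For $\pi\in S_d$, take the component of a vector $\chi$ in which position $\pi(i)$ has the colour of $i$ for all $i$. Rearranging its legs in the order $\pi(1),\dots,\pi(d)$ gives a vector $\chi_\pi\in G_1^{\otimes a}\otimes G_2^{\otimes b}\otimes E^{\otimes c}$.

Choose unit vectors $u^\pm\in\mathbb C^2$ with inner product $q$. Put $u_\pi=\bigotimes u^{\operatorname{sign}(\pi(j)-\pi(i))}$, where the product is over all pairs $i<j$ except those coloured $(G_1,G_2)$. Expanding both sides gives
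$$a!\,b!\,c!\,\langle\chi,\chi\rangle_*=\Big\|\sum_\pi\chi_\pi\otimes u_\pi\Big\|^2, \tag{3}$$
with the undeformed norm on the right.

The new form agrees with the $q$-inner product on $\mathcal S_{12}$ and on $\mathcal S_{21}$. Between the two spaces we have
$$\langle\zeta,\zeta'\rangle=\sum_{a,b\ge1,\;c\ge0}q^{ab}\langle\zeta^{abc},\zeta'^{abc}\rangle_* .$$
Cauchy–Schwarz gives the inequality.

In the equality case only $a=b=1$ can occur, and $\chi=\zeta'-\varepsilon\zeta$ is null for the form. Since $u^+,u^-$ is a basis of $\mathbb C^2$, the distinct vectors among the $u_\pi$ are linearly independent. For $\pi\ne\pi'$, we have $u_\pi=u_{\pi'}$ exactly when $\pi(1),\pi(2)$ are adjacent and $\pi'$ is obtained by exchanging them. So (3) gives $\chi_\pi=0$ when these positions are not adjacent, and $\chi_\pi+\chi_{\pi'}=0$ when they are. Since $\zeta$ and $\zeta'$ have disjoint colour patterns, this is the assertion. ∎

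Let $L_0,L_1,\dots$ be copies of $L=\ell^2$. Let $\mathcal W_k\subset F(H\oplus L_1\oplus\dots\oplus L_k)$ be the closed span of the words $we_1\cdots e_kw'$, where $e_j\in L_j$ and $w,w'$ are words in $H$.

**Lemma 2.** *For large $k$, the map*
$$J_k(we_1\cdots e_kw')=w\otimes(e_1\otimes\dots\otimes e_k)\otimes w'$$
*extends to an isomorphism $\mathcal W_k\to F(H)\otimes L^{\otimes k}\otimes F(H)$, and $\|J_k^{\pm1}\|\to1$. If $Z$ is a polynomial in the operators $\ell(h),\ell(h)^*$ with $h\in H$, then $\|J_kZJ_k^{-1}-Z\otimes1\|\to0$.*

*Proof.* Expand $\langle we_1\cdots e_kw',\,uf_1\cdots f_ku'\rangle$. Only matchings that pair each $e_j$ with $f_j$ contribute. Suppose that $a$ letters of $w$ are matched into $u'$, and $b$ letters of $w'$ are matched into $u$. Each of these letters crosses the whole block, and the two groups cross each other. By (F1), these matchings contribute
$$q^{k(a+b)+ab}\prod_j\langle e_j,f_j\rangle\;\big\langle\Sigma D_{a,b}(w\otimes w'),\,D_{b,a}(u\otimes u')\big\rangle .$$
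Here $D_{a,b}:F\otimes F\to F\otimes H_q^{\otimes a}\otimes H_q^{\otimes b}\otimes F$ is the adjoint of concatenating the first two factors and the last two factors, and $\Sigma$ flips the middle factors.

The term $a=b=0$ is the product inner product, and $\|D_{a,b}\|\le C$. Therefore
$$\big|\,\|\zeta\|^2-\|J_k\zeta\|^2\big|\le C^2\big((1-|q|^k)^{-2}-1\big)\|J_k\zeta\|^2 .$$
This proves the first assertion. For the second, conjugation by $J_k$ turns $\ell(h)$ into $\ell(h)\otimes1\otimes1$, and it turns $\ell(h)^*$ into $\ell(h)^*\otimes1\otimes1+q^k\,q^N\otimes1\otimes\ell(h)^*$. ∎

## 3. The main proposition

**Proposition 3.** *Let $0<|q|,|t|<1$. Let $P=\Gamma_t(K_{\mathbb R},V)$ with $V$ large, and let $M=\Gamma_q(H_{\mathbb R},U)$. Let $\theta:P\to pM_n(M)p$ be a unital normal embedding whose range admits a faithful normal conditional expectation. Then $|t|\le|q|$.*

*If $|t|=|q|$, then $t=q$, and there exist*

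- *a Hilbert space $\mathcal E$ and commuting operators $A_\alpha$ on it with $\sum_\alpha A_\alpha^*A_\alpha=1$,*
- *an isometry $W:\mathcal E\otimes F(H)\to\mathbb C^n\otimes F(H)$ that intertwines the actions of $M'$ and has $WW^*=p$,*

*such that $\Theta=W^*\theta(\cdot)W:P\to B(\mathcal E)\bar\otimes M$ satisfies*
$$\Theta\circ T_q=(\Phi\otimes T_q)\circ\Theta,\qquad\text{where }\ \Phi(B)=\sum_\alpha A_\alpha^*BA_\alpha . \tag{4}$$

**Notation for the proof.** Put $\mathcal F(H\oplus G)=\mathbb C^n\otimes F(H\oplus G)\otimes\mathbb C^n$ and $\mathcal F=\mathcal F(H)$. Then $\mathcal M=M_n\otimes M\otimes1$ is in standard form on $\mathcal F$, with commutant $\mathcal M'=1\otimes M'\otimes M_n$.

Compose the vacuum state of $P$ with the expectation. This gives a normal state $\psi$ on $\mathcal M$ with support $p$. Let $\Xi\in\mathcal F$ be its vector in the positive cone. By Takesaki's theorem on conditional expectations, the isometry $a\Omega\mapsto\theta(a)\Xi$ intertwines the modular conjugations. It therefore intertwines the action of $P'$ with a normal homomorphism $\theta':P'\to\mathcal M'$. With $p'=\theta'(1)$, we have $\overline{\mathcal M'\Xi}=p\mathcal F$ and $\overline{\mathcal M\Xi}=p'\mathcal F$.

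Let $\mathcal B_\ell(G)$ be the $*$-algebra generated by $\mathcal B_\ell=M_n\otimes\mathcal A_\ell$ and the $\ell(g)$, $g\in G$. Define $\mathcal B_r$ and $\mathcal B_r(G)$ symmetrically. By (1), $\mathcal M$ commutes with $\mathcal B_r(G)$. By induction on the degree, $\mathcal B_r(G)\mathcal F$ is total in $\mathcal F(H\oplus G)$. Hence $\mathcal B_r(G)\Xi$ is dense in $p\mathcal F(H\oplus G)$.

### Step 1. Escaping particles in the source

*There are finite columns $x_m=(x_{m,i})_i$ over $\theta(P)$ and $y_m=(y_{m,i})_i$ over $\theta'(P')$ with the following properties.*

- (a) *$x_m^*x_m\to p$ and $y_m^*y_m\to p'$ in norm.*
- (b) *$\eta_m:=x_m\Xi=y_m\Xi$ is a unit vector of $\mathcal F\otimes\ell^2$, and $(B\otimes1)\eta_m\to0$ for every compact $B$.*
- (c) *$Q_m:=x_m^*y_m$ satisfies $\sup_j\|(Q_m\otimes1)\eta_j-t\eta_j\|\to0$.*
- (d) *$\|\sum_ix_{m,i}^*\otimes y_{m,i}\|_{\min}\to0$.*
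- (e) *$x_m^*\theta(a)x_m\to\theta(T_t(a))$ strongly for every $a\in P$.*

This is a weighted form of the averaging used in [BKS, H, DY]. We work on $F_t(K)$ and apply $\theta,\theta'$ at the end.

Let $D=(\Delta+\Delta^{-1})^{-1}$ on $K$, and let $(f_i)$ be an orthonormal basis of $K$. Put
$$c_m=\sum_{i\le m}\langle f_i,Df_i\rangle,\qquad k_i=c_m^{-1/2}D^{1/2}f_i\quad(i\le m).$$
Then $\sum\|k_i\|^2=1$, and $c_m\to\infty$ because $V$ is large. The operators $D^{1/2}$ and $\Delta^{\pm1/2}D^{1/2}$ are contractions. So the families $(k_i)$, $(Sk_i)$ and $(S^*k_i)$ have Gram matrices of norm at most $1/c_m$. By (F1), the corresponding *rows* of left or right creation operators have norm $o(1)$.

Define the columns
$$x=(\ell(k_i)+\ell(Sk_i)^*)_i,\qquad y=(r(k_i)+r(S^*k_i)^*)_i .$$
They differ by $o(1)$ from $(\ell(k_i))_i$ and $(r(k_i))_i$. So (1) gives, in norm,
$$x^*x\to1,\qquad y^*y\to1,\qquad x^*y\to t^N .$$
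The vector $x\Omega=y\Omega=\sum k_i\otimes\delta_i$ has degree one, and its reduced density matrix has norm at most $1/c_m$. This proves (a), (b) and (c).

The operator $\sum\ell(k_i)^*\otimes r(k_i)$ is a small row times the adjoint of a small row, which proves (d). Finally $x^*ax\Omega=x^*y\,a\Omega\to t^Na\Omega$. The sequence $x^*ax$ is bounded and $\Omega$ is separating, so (e) follows.

### Step 2. The degree does not escape

Fix a free ultrafilter $\omega$, and consider $\eta=(\eta_m)$ in the Hilbert space ultrapower $\mathcal U=(\mathcal F\otimes\ell^2)^\omega$. Let $\Pi$ be the supremum over $d$ of the projections $1_{N\le d}$, acting on $\mathcal U$.

*We claim that $\Pi\eta=\eta$.*

The projection $\Pi$ commutes with all creation and annihilation operators, and $q^N$ vanishes on $(1-\Pi)\mathcal U$. So by (1), the left and right operators commute on $(1-\Pi)\mathcal U$.

Kuzmin [K] proved that, for finite-dimensional $E$, the algebra $C^*(\ell(h):h\in E)$ on $F(E)$ is isomorphic to the Cuntz–Toeplitz algebra. By (F2) and an inductive limit, $C^*(\ell(h):h\in H)$ is nuclear. Hence $\overline{\mathcal B_\ell}$ is exact, and the representation of $\overline{\mathcal B_\ell}\odot\overline{\mathcal B_r}$ on $(1-\Pi)\mathcal U$ is min-continuous. This argument follows [S2]; the min-continuity also follows from [I, Theorem A].

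By (a) and (b), $\eta$ induces the same states as $\Xi$ on $\mathcal M$ and on $\mathcal M'$. Thus both algebras act normally on $\mathcal V=\overline{\operatorname{span}}\,\mathcal M\mathcal M'\eta$. The compression $\Pi_0$ of $1-\Pi$ to $\mathcal V$ commutes with $\mathcal B_\ell$ and $\mathcal B_r$, hence with $\mathcal M$ and $\mathcal M'$. Therefore
$$\mu(a\otimes b)=\langle\eta,\Pi_0ab\,\eta\rangle$$
is a positive, separately normal functional on $\mathcal M\odot\mathcal M'$. It is min-continuous on $\overline{\mathcal B_\ell}\odot\overline{\mathcal B_r}$.

A separately normal positive functional is min-continuous if it is so on a pair of weakly dense $C^*$-subalgebras, one of which is exact [BO, Lemma 9.2.9 and Theorem 9.3.1]. So (c) and (d) give
$$t\,\|(1-\Pi)\eta\|^2=\lim_m\mu\Big(\sum_ix_{m,i}^*\otimes y_{m,i}\Big)=0 .$$
Since $t\neq0$, the claim follows.

### Step 3. Extracting the escaping letters

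This step plays the role of Georgescu's canonical morphism.

*There is $\xi\in\mathcal F(H\oplus L)\ominus\mathcal F(H)$ with the following property. For every $G$, and every polynomial $B$ in matrix units and left and right creation and annihilation operators of vectors of $H\oplus G$,*
$$\langle\xi,B\xi\rangle=\lim_\omega\langle\eta_m,(B\otimes1)\eta_m\rangle . \tag{5}$$

We suppress the factors $\mathbb C^n$. Form $(H^{\otimes d}\otimes\ell^2)^\omega$ with the undeformed norm. Let $\Lambda_j$ be the supremum of the finite rank projections of $H$, acting on the $j$-th leg. The $\Lambda_j$ commute, and their common kernel $\mathcal L_d$ is a unitary $S_d$-module. Their joint spectral decomposition is
$$(H^{\otimes d}\otimes\ell^2)^\omega=\bigoplus_{I\subset\{1,\dots,d\}}H^{\otimes I^c}\otimes\mathcal L_{|I|}.$$

By Step 2, $\eta$ is the sum of its homogeneous components. By (b), its components with $I=\emptyset$ vanish. The others involve only a separable $S_l$-submodule $\mathcal L_l^0$ of each $\mathcal L_l$, $l\geq1$. The space $L^{\otimes l}$ contains infinitely many copies of the regular representation of $S_l$. So we can embed $\mathcal L_l^0$ into it isometrically and equivariantly.

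The space $\bigoplus_{I\ne\emptyset}(H\oplus G)^{\otimes I^c}\otimes\mathcal L^0_{|I|}$ now embeds both into $((H\oplus G)^{\otimes d}\otimes\ell^2)^\omega$ and into $(H\oplus G\oplus L)^{\otimes d}$. Both embeddings preserve the undeformed norm. Both commute with permutations of legs, with insertion of a fixed vector of $H\oplus G$, and with contraction against such a vector.

The $q$-inner product and the operator $B$ are built from these operations. So the vector $\xi$ corresponding to $\eta$ satisfies (5).

### Step 4. Exchanging two escaping particles

For $b\in\mathcal B_r(G)$, (5) and (a) give $\|b\xi\|=\lim_\omega\|x_mb\Xi\|=\|b\Xi\|$. The mirror statement holds as well. We can therefore define partial isometries $X,Y:\mathcal F(H\oplus G)\to\mathcal F(H\oplus G\oplus L)$ by
$$X(b\Xi)=b\xi\quad(b\in\mathcal B_r(G)),\qquad Y(a\Xi)=a\xi\quad(a\in\mathcal B_\ell(G)),$$
with $X^*X=p$ and $Y^*Y=p'$. These definitions are compatible as $G$ grows. The operator $X$ commutes with $\mathcal B_r(G)$, and $Y$ commutes with $\mathcal B_\ell(G)$. Both preserve the number of $G$-letters, because the gauge group of $G$ normalizes these algebras and fixes $\Xi$ and $\xi$.

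By (5) and separate normality,
$$\langle\xi,ab\,\xi\rangle=\langle\eta,ab\,\eta\rangle\qquad(a\in\mathcal M,\ b\in\mathcal M'). \tag{6}$$
In particular $p\xi=p'\xi=\xi$, so $pX=X$ and $p'Y=Y$. From (6) and (e),
$$X^*\theta(a)X=\theta(T_t(a))\quad\text{on }\mathcal F\qquad(a\in P). \tag{7}$$

For $a\in\mathcal B_\ell(G)$ and $b\in\mathcal B_r(G)$, (5) gives $\langle Xb\Xi,Ya\Xi\rangle=\lim_\omega\langle b\Xi,Q_ma\Xi\rangle$. Thus $X^*Y$ is the weak limit along $\omega$ of $Q_m$ on $\mathcal F(H\oplus G)$.

Write $X_j,Y_j$ for these operators when the new letters are placed in $L_j$. Taking $G=L_2$ and using (6) and (c), we get
$$\langle X_1X_2\Xi,\,Y_1X_2\Xi\rangle=\lim_\omega\langle\xi,Q_m\xi\rangle=\lim_\omega\langle\eta,Q_m\eta\rangle=t .$$

Both vectors on the left have norm one. The first is a limit of vectors $bX_1\Xi$ with $b\in\mathcal B_r(L_2)$. In these vectors every word has an $L_1$-letter, and no $L_2$-letter precedes an $L_1$-letter. Since $X_1$ also preserves the number of $L_2$-letters, $X_1X_2\Xi\in\mathcal S_{12}$. Similarly $Y_1X_2\Xi\in\mathcal S_{21}$. Lemma 1 now gives $|t|\le|q|$.

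**From now on assume $t=\varepsilon q$ with $\varepsilon=\pm1$.** Lemma 1 then gives
$$X_1X_2\Xi\in\mathcal W_2,\qquad Y_1X_2\Xi=\varepsilon\sigma X_1X_2\Xi . \tag{8}$$
The operator $X_1$ is isometric on the range of $p$ and preserves the number of $L_2$-letters. So $\xi$ lies in the subspace $\mathcal F^{(1)}\subset\mathcal F(H\oplus L)$ with exactly one $L$-letter.

### Step 5. Long blocks

Let $\mathcal X=\operatorname{span}\{a\,\ell(e)\,a':a,a'\in\mathcal B_\ell,\ e\in L\}$.

*There is a net $Z_\nu\in\mathcal X$ that consists of contractions and converges strongly to $X$ on every $\mathcal F(H\oplus G)$.*

On $\mathcal F\oplus\mathcal F^{(1)}$, consider the unital $*$-algebra generated by $\mathcal B_\ell\oplus0$ and by $\mathcal X$, viewed as maps $\mathcal F\to\mathcal F^{(1)}$. By (2), its corner of maps $\mathcal F\to\mathcal F^{(1)}$ is exactly $\mathcal X$. Since $\mathcal X\mathcal F$ is total in $\mathcal F^{(1)}$, its commutant is $\mathcal M'$ acting diagonally. So $X$ lies in its bicommutant, and Kaplansky's theorem gives the net for $G=0$.

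By (2), $Z_\nu^*Z_\nu$ acts on $\mathcal F(H\oplus G)$ as an element of $\mathcal B_\ell$ that does not depend on $G$. So the norm bound persists. The convergence persists because $Z_\nu$ and $X$ commute with $\mathcal B_r(G)$. This proves the claim, and its mirror image holds for $Y$.

It follows that $X_iY_j=Y_jX_i$ for $i\ne j$. Also $X_j\Xi=Y_j\Xi$. Hence the unit vector $\xi_k=X_1\cdots X_k\Xi$ satisfies, for each $j<k$,
$$\xi_k=Y_k\cdots Y_1\Xi=X_1\cdots X_{j-1}\,Y_k\cdots Y_{j+2}\,X_jX_{j+1}\Xi . \tag{9}$$

By (8), in $X_jX_{j+1}\Xi$ the single $L_j$-letter is immediately followed by the single $L_{j+1}$-letter. Left and right creation and annihilation of vectors orthogonal to $L_j\oplus L_{j+1}$ preserve this property. By the claim, so do the other factors in (9). This holds for every $j$, and in each degree the different colour patterns form a direct sum. Therefore
$$\xi_k\in\mathcal W_k .$$

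### Step 6. The state to the left of the block is normal

Put $\mathcal H=\mathbb C^n\otimes F(H)$. Since $X$ commutes with the right matrix units, we regard it as an operator on $\mathcal H$. Let
$$R:\mathcal H\otimes L\to\mathbb C^n\otimes F(H\oplus L),\qquad R(w\otimes e)=we .$$
This is an isometry commuting with $\mathcal M$. By the mirror image of (2), $R^*bR=T_q(b)\otimes1$ for $b\in\mathcal A_r$.

For large $k$ put $\zeta_k=J_k\xi_k\in\mathcal H\otimes\mathcal K_k$, where $\mathcal K_k=L^{\otimes k}\otimes F(H)\otimes\mathbb C^n$. Note that $\mathcal K_{k+1}=L\otimes\mathcal K_k$. Using a shift-invariant Banach limit, define a state on $B(\mathcal H)$ by
$$\rho(B)=\operatorname{LIM}_k\langle\zeta_k,(B\otimes1)\zeta_k\rangle .$$
By (9), $\xi_k$ induces $\psi$ on $\mathcal B_\ell$. So $\rho=\psi$ on $\mathcal B_\ell$, by Lemma 2.

Let $Z\in\mathcal X$ be a contraction with $\delta:=\|Z\Xi-\xi\|<1$, and let it create its letter in $L_0$. Both $Z$ and $X_0$ commute with $Y_1,\dots,Y_k$, so $\|Z\xi_k-X_0\xi_k\|\le\delta$. The vector $X_0\xi_k$ is a copy of $\xi_{k+1}$. Applying Lemma 2 with $H\oplus L_0$ in place of $H$, we obtain
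$$\limsup_k\|(Z\otimes1)\zeta_k-(R\otimes1)\zeta_{k+1}\|\le\delta . \tag{10}$$

*The essential norm of $R^*Z$ is at most $|q|$.* To see this, choose a finite-dimensional $E\subset H$ containing all vectors of $H$ that occur in $Z$. Put $\mathcal H_E=\mathbb C^n\otimes F(E)$.

- On $\mathcal H_E$ the operator $R^*Z$ is compact. Indeed $R^*a\ell(e)a'w=aq^Na'w\otimes e$, and $q^N$ is compact on $F(E)$.
- For $w\perp\mathcal H_E$, apply Lemma 1 with $G_1=L$ and $G_2=H\ominus E$. We have $Zw\in\mathcal S_{12}$ and $RR^*Zw\in\mathcal S_{21}$. Hence $\|R^*Zw\|\le|q|\,\|w\|$.

Let $\rho_s$ be the singular part of $\rho$, which vanishes on compact operators. By (10) and the essential norm bound,
$$(1-\delta)^2\le\rho(Z^*RR^*Z)\le1-(1-q^2)\|\rho_s\| .$$
By Step 5, $\delta$ can be made arbitrarily small. Thus **$\rho$ is normal**, and consequently $\rho=\psi$ on $\mathcal M$.

Let $\mathcal E\subset p\mathcal H$ be the support of $\rho$. For $B\in B(\mathcal H)$, (10) and shift invariance give
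$$\rho\big(Z^*(1-RR^*)Z\big)\le\delta^2,\qquad\big|\rho\big(Z^*R(B\otimes1)R^*Z\big)-\rho(B)\big|\le2\delta\|B\| .$$
Let $Z=Z_\nu\to X$, using normality of $\rho$, and take for $B$ the projection onto $\mathcal E^\perp$. We get $X\mathcal E\subset R(\mathcal E\otimes L)$. So, for an orthonormal basis $(e_\alpha)$ of $L$, there are $A_\alpha\in B(\mathcal E)$ with
$$Xw=\sum_\alpha(A_\alpha w)\,e_\alpha\quad(w\in\mathcal E),\qquad\sum_\alpha A_\alpha^*A_\alpha=1 . \tag{11}$$

### Step 7. End of the proof

**Commutativity.** By (8) and Step 5, $X_2X_1\Xi=Y_1X_2\Xi=\varepsilon\sigma X_1X_2\Xi$. All these operators commute with $\mathcal B_r$, so $X_2X_1=\varepsilon\sigma X_1X_2$ on $\mathcal H$. Since $X$ commutes with right creation of the other auxiliary letter, (11) yields $A_\beta A_\alpha=\varepsilon A_\alpha A_\beta$.

Suppose that $\varepsilon=-1$. For $w\in\mathcal E$, the tensor $(A_{\alpha_1}\cdots A_{\alpha_k}w)_{\alpha_1,\dots,\alpha_k}$ is then antisymmetric and has norm $\|w\|$. Fix $\beta$. The $k$ parts of this tensor on which $\alpha_j=\beta$, for $j=1,\dots,k$, have disjoint supports. Each has norm $\|A_\beta w\|$. So $k\|A_\beta w\|^2\le\|w\|^2$ for every $k$, and all $A_\beta$ vanish. This contradicts (11). Hence $t=q$ and the $A_\alpha$ commute.

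**The isometry $W$.** Let $b\in\mathcal A_r$ be a Wick word of degree $d\geq1$, and let $b_{\mathcal E}$ be its compression to $\mathcal E$. For $w,w'\in\mathcal E$,
$$\langle w,bw'\rangle=\langle Xw,bXw'\rangle=q^d\sum_\alpha\langle A_\alpha w,bA_\alpha w'\rangle .$$
So $b_{\mathcal E}=q^d\Phi(b_{\mathcal E})$, which forces $b_{\mathcal E}=0$. It follows that $\langle w,bw'\rangle=\langle w,w'\rangle\langle\Omega,b\Omega\rangle$ for all $b\in\mathcal A_r$.

Thus $W(w\otimes b\Omega)=bw$ defines an isometry that intertwines the actions of $M'$. The projection $WW^*$ lies in $\mathcal M$ and is at most $p$. Its range contains $\mathcal E$, so $\psi(WW^*)=\rho(WW^*)=1$. Hence $WW^*=p$.

**The intertwining relation.** For $a\in\mathcal M$, $b\in\mathcal A_r$ and $w,w'\in\mathcal E$, (11) gives
$$\langle bw,X^*aXw'\rangle=\sum_\alpha\langle T_q(b)A_\alpha w,\,aA_\alpha w'\rangle=\big\langle w\otimes b\Omega,\ (\Phi\otimes T_q)(W^*aW)\,(w'\otimes\Omega)\big\rangle .$$
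Since $\Omega$ is separating, $W^*X^*aXW=(\Phi\otimes T_q)(W^*aW)$. Together with (7), this is (4). ∎

## 4. Proof of Theorem A and Corollary B

Put $P=\Gamma_t(K_{\mathbb R},V)$. Since $M$ is a factor of type II$_1$ or III, it is also isomorphic to a corner of a matrix algebra over $P$. Applying Proposition 3 in both directions gives $|t|=|q|$. Hence $t=q$, and we obtain an isomorphism $\Theta:P\to B(\mathcal E)\bar\otimes M$ satisfying (4).

The fixed points of $T_q$ are scalar, so the same is true of $\Phi$. But
$$\Phi(A_\beta)=\sum_\alpha A_\alpha^*A_\alpha A_\beta=A_\beta .$$
So every $A_\beta$ is scalar. Then $\Phi$ is the identity, which forces $\dim\mathcal E=1$. Thus $W$ is a column $v\in M_{n,1}(M)$, and $\Theta:P\to M$ intertwines the maps $T_q$.

The powers of $T_q$ converge to the vacuum state, so $\Theta$ preserves the vacuum states. The unitary $a\Omega\mapsto\Theta(a)\Omega$ intertwines the operators $q^N$. It therefore restricts to a unitary $O:K\to H$ between their $q$-eigenspaces.

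For $k\in K_{\mathbb R}$ and $g\in H_{\mathbb R}'$, the self-adjoint operators $\Theta(s(k))$ and $r(g)+r(g)^*$ commute. So $\langle g,Ok\rangle$ is real, and hence $Ok\in H_{\mathbb R}$. By symmetry $OK_{\mathbb R}=H_{\mathbb R}$. Since $\Omega$ is separating, $\Theta(s(k))=s(Ok)$. That is, $\Theta=\Gamma_q(O)$.

For uniqueness, it suffices to show that $\operatorname{Ad}u=\Gamma_q(O)$ on $M$ forces $u$ to be scalar. This is [I, Corollary G], and here it has a short proof. Take the columns $x,y$ of Step 1 for $M$, and let $x^O$ be the entrywise image of $x$ under $\Gamma_q(O)$. Then $x^Ou\Omega=ux\Omega=yu\Omega$, and by (1),
$$(x^O)^*y=\Big(\sum_i\langle Ok_i,k_i\rangle\Big)q^N+o(1).$$
Since $\|yu\Omega\|\to1$, we get $|\langle u\Omega,q^Nu\Omega\rangle|\ge1$. Hence $u\Omega\in\mathbb C\Omega$.

Parts 1 and 2 of Corollary B are the case $n=1$, $p=1$. For part 3, the equations $v^*v=1$ and $vv^*=p$ force $p$ to have trace one. ∎

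## 5. Proof of Theorem C

Here $\theta$ is automatically injective and its range has an expectation. So Proposition 3 applies and gives $t=q$. An orthonormal basis of $\mathcal E$ splits $W$ into columns $v_j$ with $v_i^*v_j=\delta_{ij}$ and $\sum v_jv_j^*=p$. Hence $m=\dim\mathcal E$ is an integer, and it remains to diagonalize $\Theta:P\to M_m\otimes M$.

**The map $\Phi$.** Let $(z_\alpha)$ be a joint eigenvalue of the commuting matrices $A_\alpha$, so that $\sum|z_\alpha|^2=1$. Then $A=\sum\bar z_\alpha A_\alpha$ is a contraction. The spaces $\ker(A-1)$ and $\operatorname{ran}(A-1)$ are therefore orthogonal complements, and both are invariant under all $A_\alpha$. For $w$ in the first, $\sum\|A_\alpha w-z_\alpha w\|^2=0$.

By induction, the $A_\alpha$ are diagonal in an orthonormal basis. So $\Phi$ is the Schur multiplier by a Gram matrix of unit vectors. Its fixed points form a unital $*$-algebra $\mathcal D$. Its other eigenspaces are orthogonal to $\mathcal D$ for the normalized trace $\operatorname{tr}$.

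**The image of a field.** Let $k$ be a real unit vector and $y=\Theta(s(k))$. By (4), the degree $d$ part of $y$ has matrix coefficients in the $q^{1-d}$-eigenspace of the contraction $\Phi$. So only $d=0,1$ occur:
$$y=b\otimes1+\sum_\beta B_\beta\otimes s(h_\beta).$$
Here $(h_\beta)$ is a real orthonormal basis, $b$ and the $B_\beta$ are self-adjoint, and $B_\beta\in\mathcal D$.

We show that $b=0$. The $q$-Hermite polynomials
$$\mathsf H_2=x^2-1,\qquad\mathsf H_3=x^3-(2+q)x,\qquad\mathsf H_4=x^4-(3+2q+q^2)x^2+1+q+q^2$$
satisfy $\mathsf H_j(s(k))\Omega=k^{\otimes j}$. By (4), the degree $j-2$ part of $\mathsf H_j(y)$ has coefficients in the $q^2$-eigenspace of $\Phi$. These coefficients are therefore orthogonal to $\mathcal D$. Put
$$D=\sum_\beta B_\beta^2,\qquad G=b^2+D,\qquad\kappa=\sum_\gamma\operatorname{tr}(bB_\gamma bB_\gamma)+q\sum_{\beta,\gamma}\operatorname{tr}(B_\beta B_\gamma B_\beta B_\gamma).$$

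We use this orthogonality three times. For $j=2$, pair the constant term with $D$. For $j=3$, pair the coefficient of $h_\gamma$ with $B_\gamma$ and sum over $\gamma$. For $j=4$, pair the coefficient of $h_\gamma h_\gamma$ with $1$ and sum over $\gamma$. Wick's formula gives
$$\begin{aligned}
\operatorname{tr}(GD)&=\operatorname{tr}D,\\
2\operatorname{tr}(GD)+\kappa&=(2+q)\operatorname{tr}D,\\
3\operatorname{tr}(GD)+2\kappa+\operatorname{tr}(b^2D)+q^2\operatorname{tr}(D^2)&=(3+2q+q^2)\operatorname{tr}D .
\end{aligned}$$
On each left side, two positions of $y^j$ are either both filled by $b$ or contracted with each other. Adjacent positions give $\operatorname{tr}(GD)$, positions at distance two give $\kappa$, and positions at distance three give the last two terms.

The first two equations give $\kappa=q\operatorname{tr}D$. The third becomes
$$\operatorname{tr}(b^2D)+q^2\operatorname{tr}(D^2)=q^2\operatorname{tr}D=q^2\operatorname{tr}(b^2D)+q^2\operatorname{tr}(D^2).$$
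So $\operatorname{tr}(b^2D)=0$, that is, $B_\beta b=0$ for all $\beta$. A nonzero eigenvalue of $b$ would then be an eigenvalue of $y$. The $q$-Gaussian law has no atoms [BKS], so $b=0$. Now $D-1$ lies in $\mathcal D$ and is orthogonal to it. Hence $D=1$ and $\kappa=q$.

**Simultaneous diagonalization.** Let $k'$ be a real unit vector, either equal or orthogonal to $k$. Denote its coefficients by $B'_\gamma$. We claim that
$$\sum_{\beta,\gamma}\operatorname{tr}(B_\beta B'_\gamma B_\beta B'_\gamma)=1 .$$
For $k'=k$ this is the identity $\kappa=q$. For $k'\perp k$, the product $s(k)s(k')$ is a Wick word of degree two. The constant term $\sum B_\beta B'_\beta$ of its image lies in $\mathcal D$ and is orthogonal to $\mathcal D$, so it vanishes. The claim then follows from $\tau(s(k)s(k')s(k)s(k'))=q$, because $\Theta$ preserves the trace.

Consequently $\sum_{\beta,\gamma}\|[B_\beta,B'_\gamma]\|_2^2=2-2=0$. As $k$ runs through an orthonormal basis, all the coefficient matrices therefore commute. Diagonalizing them simultaneously gives
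$$\Theta(s(k))=\operatorname{diag}\big(s(O_1k),\dots,s(O_mk)\big)$$
for real linear maps $O_j$. These are isometries because $D=1$. This is the asserted form of $\theta$.

Finally, let $M_0\subset M$ be a finite index subfactor. The $L^2$-space of its basic construction is an $M$-bimodule of right dimension $[M:M_0]$. It gives a unital normal embedding of $M$ into its amplification by $[M:M_0]$. So this index is an integer. ∎
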